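\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb}
\usepackage{amsmath}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\numberwithin{equation}{section}

\newcommand{\db}{\overline{\partial}}
\newcommand{\ddb}{i\partial\overline{\partial}}

\begin{document}

\baselineskip=15pt

\title[Zeros of one-forms along foliations]{Zeros of holomorphic one-forms along foliations of general type}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $X$ be a complex projective manifold and $F$ a regular holomorphic foliation on it. A theorem of Popa and Schnell says that if $X$ is of general type, then every holomorphic one-form on $X$ has a zero. We prove that if either $X$ or $F$ is of general type, then every holomorphic one-form along the leaves of $F$ has a zero. The same holds for one-forms with values in a nef line bundle. The form need not be closed or extend to $X$, and $F$ need not have a compact leaf or an invariant transverse measure. The main step is to show that the universal cover of a general leaf carries a nonzero pluricanonical form of finite volume.
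\end{abstract}

\maketitle

\section{Introduction}

Every holomorphic one-form on a compact Riemann surface of genus at least two has a zero. Zhang extended this to projective manifolds with ample canonical bundle \cite{Zh}. Hacon--Kov\'acs and Luo--Zhang conjectured that it holds for all manifolds of general type, and they proved it for minimal manifolds and for threefolds respectively \cite{HK}, \cite{LZ}. The conjecture was settled by Popa and Schnell, using Hodge modules on the Albanese variety \cite{PS}. See \cite{We} for logarithmic forms and \cite{Pi} for compact K\"ahler manifolds.

Let $X$ be a connected complex projective manifold, and let $F\subset TX$ be a regular holomorphic foliation. The canonical bundle of $F$ is $K_F=\det F^*$, and $F$ is said to be of general type if $K_F$ is big. A one-form along $F$ is a holomorphic section of $F^*$. We consider the question of whether such a form must have a zero when $F$, or $X$, is of general type.

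If all the leaves are compact, then the question is answered by applying \cite{PS} to a general leaf. To our knowledge it has been open for arbitrary $F$, even when $K_F$ is ample. There are two difficulties. A one-form along $F$ need not be the restriction of a one-form on $X$, so the Albanese variety is not available. Also, the leaves can have exponential growth and $F$ need not have an invariant transverse measure, so one cannot integrate by parts along them. Hodge theoretic arguments for foliations often assume such a measure, in the form of a closed positive current directed by $F$; see for example \cite[Section 3]{DPPT}.

We prove that the answer is affirmative in both cases (Corollary \ref{cor main}). More generally, assume that $K_F^a\otimes P$ is big for some $a\geq 1$ and some line bundle $P$ which is flat along the leaves. Then, for any nef line bundle $Q$, every holomorphic section of $F^*\otimes Q$ has a zero (see Theorem \ref{thm main}).

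The proof is carried out on the universal cover $M$ of a single leaf. A pluricanonical form $s\in H^0(M,K_M^m)$ defines the volume form $(s\wedge\overline{s})^{1/m}$, as in the work of Narasimhan and Simha \cite{NS}. We show that there is a nonzero $s$ with
$$
\int_M (s\wedge\overline{s})^{1/m}\,<\,\infty\, ,
$$
and that the exponent can even be lowered slightly (Theorem \ref{thm volume}). Square integrable pluricanonical forms on noncompact manifolds are classical (cf. \cite{Ko}); the point here is to reach the exponent $2/m$. This is done in finitely many steps. An extremal $L^p$ form decays exponentially, and hence it is $L^{p'}$ for some $p'<p$. The rate of decay is at least a constant multiple of the \emph{square root} of $p-2/m$, and this allows the last step to cross $2/m$.

Theorem \ref{thm volume} gives a volume form of finite mass and negative Ricci curvature on the complement of a divisor in $M$. We then apply a vanishing theorem to the Koszul complex of the one-form. The use of this complex goes back to \cite{GL} and \cite{Zh}, and the vanishing theorem is an $L^2$ counterpart of the logarithmic one of Esnault and Viehweg \cite{EV}.

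Finally, we deduce that under the hypotheses of Corollary \ref{cor main} every infinitesimal transverse symmetry of $F$ has a zero (Corollary \ref{cor symmetry}). It should be mentioned that \cite{PS} also bounds the number of pointwise independent one-forms for every value of the Kodaira dimension. We do not prove an analogue of that bound, and we do not treat singular foliations.

\section{Regular foliations and their leaves}

\subsection{Foliations of general type}

Let $X$ be a connected complex projective manifold. A \textit{regular foliation} on $X$ is a holomorphic subbundle $F\subset TX$ which is closed under the Lie bracket. Its rank will be denoted by $n$. We assume that $n\geq 1$, and we allow $F=TX$. Set
$$
K_F\,=\,\det F^*\ \ \text{ and }\ \ N_F\,=\,TX/F\, .
$$
A holomorphic line bundle on $X$ will be called \textit{flat along $F$} if it is equipped with local holomorphic frames whose transition functions are locally constant on the leaves. The transverse coordinates of foliated charts give such frames for $\det N_F^*$.

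\begin{definition}\label{def weak}
The foliation $F$ is \textit{weakly of general type} if $K_F^a\otimes P$ is big for some integer $a\geq 1$ and some line bundle $P$ which is flat along $F$.
\end{definition}

A foliation of general type is weakly of general type. Since
\begin{equation}\label{eq adjunction}
K_X\,=\,K_F\otimes\det N_F^*\, ,
\end{equation}
so is every regular foliation on a manifold of general type.

\begin{remark}
A foliation of general type can live on a uniruled manifold. Let $Y$ be a smooth compact ball quotient of dimension bigger than $n$, and let $X$ be the Grassmann bundle of $n$-planes in $TY$. The totally geodesic complex $n$-balls lift to the leaves of a regular foliation $F$ on $X$, and $F$ is isomorphic to the tautological bundle. The line bundle $K_F$ is ample because $T^*Y$ is ample.
\end{remark}

We fix some conventions. The curvature of a Hermitian line bundle is $\ddb\varphi$, where $e^{-\varphi}$ is the squared norm of a local holomorphic frame. If $\nu$ is a smooth positive volume form on a complex manifold, which in local coordinates is $e^\psi$ times the Lebesgue measure, we put
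$$
\Theta(\nu)\,=\,\ddb\psi\, .
$$
Thus $\nu$ is a Hermitian metric on the anticanonical bundle with curvature $-\Theta(\nu)$. The letter $C$ will denote various positive constants.

\subsection{The geometry of a leaf}\label{sect leaf}

Assume that $F$ is weakly of general type. By Kodaira's lemma, after replacing $K_F^a\otimes P$ by a power, there is an ample line bundle $A$ and a nonzero section
$$
\sigma\,\in\, H^0(X,\,K_F^a\otimes P\otimes A^{-1})\, .
$$
Fix a Hermitian metric on $A$ with positive curvature, and write this curvature as $a\omega$. The K\"ahler form $\omega$ induces a metric on $K_F$. Fix a Hermitian metric on $P$ also, and scale $\sigma$ so that $|\sigma|\leq 1$.

Take a leaf of $F$ on which $\sigma$ is not identically zero, and let $M$ be its universal cover. Pullbacks to $M$ will be denoted by the same symbols. Unless stated otherwise, norms of tensors on $M$ are taken with respect to $\omega$. Let $Z\subset M$ be the zero set of $\sigma$, and let $r$ be the distance from a fixed point of $M$. Since $M$ is simply connected, the pullback of $P$ has a nowhere vanishing flat section $e_P$. Define
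\begin{equation}\label{eq mu}
w\,=\,\frac{1}{a}\log|\sigma|^2\, ,\qquad g\,=\,-\frac{1}{a}\log|e_P|^2\, ,\qquad \mu\,=\,e^{w+g}\,\omega^n\, .
\end{equation}

\begin{definition}
A function $u:M\longrightarrow[-\infty,\infty)$ will be called \textit{logarithmic} if
\begin{itemize}
\item locally $u$ is the sum of a smooth function and finitely many functions $c\log|f|^2$, where $c>0$ and $f\not\equiv 0$ is holomorphic, and
\item the form $\ddb u$ is bounded on $M_u:=\{u>-\infty\}$.
\end{itemize}
\end{definition}

Sums and positive multiples of logarithmic functions are logarithmic. A logarithmic function satisfies the inequality $\ddb u\geq -C\omega$ on $M$ in the sense of currents.

\begin{lemma}\label{lem leaf}
The following statements hold.
\begin{enumerate}
\item Every point of $M$ is the center of a holomorphic chart onto the unit ball in which $\omega$ is comparable with the Euclidean metric, with constants independent of the point. In particular, $\omega$ is complete.
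\item The functions $w$, $g$ and $-g$ are logarithmic, and so is $\log|s|^2$ for every nonzero $s\in H^0(M,K_M^m)$. Moreover, $w\leq 0$ and $M_w=M\setminus Z$.
\item We have $\Theta(\mu)=\omega$ on $M\setminus Z$.
\item There is a number $h>0$ such that $\int_M e^{-hr}\mu<\infty$.
\end{enumerate}
\end{lemma}

\begin{proof}
Fix a finite foliated atlas of $X$. Every point of $X$ is the center of a coordinate ball in a plaque, of radius independent of the point, and these balls can be taken in fixed compact subsets of the charts. They lift injectively to $M$. This proves (1).

The curvature forms of $K_F$, $P$ and $A$ are bounded because $X$ is compact. This gives (2).

Write locally $\sigma=f\cdot(dz_1\wedge\cdots\wedge dz_n)^a\otimes e_P\otimes\ell^{-1}$, where $\ell$ is a holomorphic frame of $A$ with $|\ell|^2=e^{-\varphi}$. Then $\mu$ is a constant multiple of $|f|^{2/a}e^{\varphi/a}$ times the Lebesgue measure. Since $\ddb\varphi=a\omega$, statement (3) follows.

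Two local flat frames of $P$ have a locally constant ratio on each leaf. Hence $dg$ is the pullback of a smooth one-form along the leaves defined on all of $X$, and so it is bounded. Consequently, $\mu\leq Ce^{Cr}\omega^n$. The Ricci form of $(M,\omega)$ is the negative of the curvature of $K_F$, so it is bounded. By Bishop's comparison theorem, the volume of balls in $M$ grows at most exponentially. This proves (4).
\end{proof}

\begin{lemma}\label{lem log}
Let $u$ be a logarithmic function on $M$.
\begin{enumerate}
\item If $\int_M e^u\omega^n<\infty$, then $u$ is bounded above, and
$$
\int_{M_u}|\partial u|^2e^u\,\omega^n\,<\,\infty\, .
$$
\item If $u\leq -1$, then for all sufficiently small $\epsilon>0$,
$$
\omega_\epsilon\,:=\,\omega-\epsilon\,\ddb\log(-u)
$$
is a complete K\"ahler form on $M_u$, and
\begin{equation}\label{eq compare}
\tfrac{1}{2}\,\omega\,\leq\,\omega_\epsilon\,\leq\,2\omega+i\partial u\wedge\db u\, .
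\end{equation}
\end{enumerate}
In particular, $M_u$ admits a complete K\"ahler metric whenever $u$ is bounded above.
\end{lemma}

\begin{proof}
In the charts of Lemma \ref{lem leaf}(1), the function $u+C|z|^2$ is plurisubharmonic for a fixed $C$. The mean value inequality for its exponential gives $e^u\leq C\int_Me^u\omega^n$ at every point.

Fix a smooth convex function $\zeta$ on $\mathbb R$ with $\zeta(t)=0$ for $t\leq -1$ and $\zeta(t)=t$ for $t\geq 1$. For $T>0$, the function $u_T=\zeta(u+T)-T$ is smooth on $M$. It is constant outside $\Omega_T=\{u\geq -T-1\}$, while on $\Omega_T$ we have $u_T\leq u+1$ and $\Delta u_T\geq -C$. Here $\Delta=\mathrm{div}\circ\mathrm{grad}$, and $C$ is independent of $T$. Let $\theta$ be a compactly supported function with $0\leq\theta\leq 1$ and $|d\theta|\leq 1$. Integrating by parts with respect to $\omega^n$,
\begin{align*}
\int\theta^2e^{u_T}|du_T|^2
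\,&=\,-\int\theta^2e^{u_T}\Delta u_T-2\int\theta\, e^{u_T}\langle d\theta,\,du_T\rangle\\
&\leq\,(C+2)\int_{\Omega_T}e^{u+1}+\frac12\int\theta^2e^{u_T}|du_T|^2\, .
\end{align*}
So the left-hand side is bounded independently of $\theta$ and $T$. Since $\omega$ is complete, we may let $\theta$ tend to $1$. Letting $T\to\infty$, we get (1).

To prove (2), note that
$$
\omega_\epsilon\,=\,\omega+\epsilon\,\frac{\ddb u}{-u}+\epsilon\,\frac{i\partial u\wedge\db u}{u^2}\, .
$$
For small $\epsilon$ the middle term lies between $-\omega/2$ and $\omega/2$. This gives \eqref{eq compare}, and it shows that both $r$ and $\log(-u)$ are Lipschitz for $\omega_\epsilon$. Their sum is a proper function on $M_u$. Hence $\omega_\epsilon$ is complete.
\end{proof}

\subsection{Two $L^2$ existence theorems}

We shall use the following standard results. For the first, see \cite[Ch.~VIII, Theorem 6.1]{Dem}. The second follows from the Bochner--Kodaira--Nakano inequality on a complete manifold; see \cite{AV} and \cite[Ch.~VIII, Theorems 3.2 and 4.5]{Dem}.

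\begin{theorem}\label{thm L2}
Let $(U,\eta)$ be a K\"ahler manifold of dimension $n$, and let $E$ be a holomorphic line bundle on $U$ with a smooth Hermitian metric.
\begin{enumerate}
\item Assume that $U$ admits some complete K\"ahler metric, and that the curvature of $E$ is at least $\kappa\eta$, where $\kappa>0$. For every $\db$-closed $E$-valued $L^2$ form $\beta$ of type $(n,1)$, there is an $L^2$ form $t$ with $\db t=\beta$ and $\Vert t\Vert^2\leq\kappa^{-1}\Vert\beta\Vert^2$.
\item Assume that $\eta$ is complete, and that the curvature of $E$ is $-\eta$. Let $\beta$ be a $\db$-closed $E$-valued $L^2$ form of type $(p,q)$ with $p+q<n$. If $q\geq 1$, then $\beta=\db t$ for an $L^2$ form $t$. If $q=0$, then $\beta=0$.
\end{enumerate}
\end{theorem}

\section{Pluricanonical forms of finite volume}\label{sect volume}

In this section we keep the set-up of Section \ref{sect leaf}. For a nonzero $s\in H^0(M,K_M^m)$, let $M(s)$ be the complement in $M$ of the union of $Z$ and the zero set of $s$. For $\lambda>0$, consider the volume form
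\begin{equation}\label{eq nu}
\nu_{s,\lambda}\,:=\,\big(|s|^{2/m}\omega^n\big)^{\lambda}\mu^{1-\lambda}\,=\,|s|^{2\lambda/m}\,e^{(1-\lambda)(w+g)}\,\omega^n
\end{equation}
on $M(s)$, and put
$$
I_\lambda(s)\,:=\,\int_{M(s)}\nu_{s,\lambda}\, .
$$
Locally $|s|^{2/m}\omega^n$ is $|f|^{2/m}$ times the Lebesgue measure, with $f$ holomorphic. So Lemma \ref{lem leaf}(3) gives
\begin{equation}\label{eq curvature}
\Theta(\nu_{s,\lambda})\,=\,(1-\lambda)\,\omega\, .
\end{equation}
Note that for $\lambda\geq 1$, the factor $e^{(1-\lambda)(w+g)}$ in \eqref{eq nu} has a positive lower bound on each compact subset of $M$.

\subsection{Square integrable forms}

We begin with the usual construction of one square integrable form.

\begin{lemma}\label{lem start}
There is an integer $m\geq 2$ and a nonzero $s\in H^0(M,K_M^m)$ such that $I_m(s)<\infty$.
\end{lemma}

\begin{proof}
By Lemma \ref{lem log}, applied to $w$, the manifold $U=M\setminus Z$ admits a complete K\"ahler metric. Take a relatively compact coordinate ball $\{|z|<1/2\}$ in $U$. Let $0\leq\theta\leq 1$ be a smooth function with compact support in this ball which is $1$ near the origin. For $0<\epsilon<1/2$, set
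$$
\varphi_\epsilon\,=\,n\,\theta\log(|z|^2+\epsilon)\,\leq\,0\, .
$$
We have $\ddb\varphi_\epsilon\geq -C\omega$ with $C$ independent of $\epsilon$. Fix $m\geq C+2$. Then the metric $\mu^{1-m}e^{-\varphi_\epsilon}$ on $E=K_U^{m-1}$ has curvature at least $\omega$.

Regard $t=\theta\cdot(dz_1\wedge\cdots\wedge dz_n)^m$ as an $E$-valued $(n,0)$-form. The functions $\varphi_\epsilon$ are uniformly bounded on the support of $\db t$. Hence Theorem \ref{thm L2}(1) gives forms $t_\epsilon$ with $\db t_\epsilon=\db t$ whose $L^2$ norms, for the above metrics, are bounded independently of $\epsilon$. The section $s_\epsilon=t-t_\epsilon$ is holomorphic on $U$, and it is square integrable for the metric $\mu^{1-m}$ on $E$. In particular, it is locally square integrable on $M$, so it extends holomorphically across $Z$.

If $s_\epsilon$ were zero for every $\epsilon$, then the integral of $(|z|^2+\epsilon)^{-n}$ near the origin would be bounded as $\epsilon\to 0$, which is false. So some $s_\epsilon$ is nonzero. Its square integrability is the condition $I_m(s_\epsilon)<\infty$.
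\end{proof}

From now on $m$ is fixed as in Lemma \ref{lem start}. A number $\lambda\in(0,m]$ will be called \textit{admissible} if $I_\lambda(s)<\infty$ for some nonzero $s\in H^0(M,K_M^m)$.

\subsection{Decay of extremal forms}

The next proposition combines two known ideas. The passage from an $L^p$ problem to a weighted $L^2$ problem, by means of H\"older's inequality, is used by Berndtsson and P\u{a}un in \cite{BP}. Estimates for the Bergman projection with weights of small gradient go back to \cite{DF}, \cite{Del} and \cite{BC}; we give a direct proof of the one that is needed.

\begin{proposition}\label{prop decay}
Let $\lambda\in(1,m]$ be admissible. Then there is a nonzero $s\in H^0(M,K_M^m)$ such that
$$
\int_{M(s)}e^{r\sqrt{\lambda-1}}\,\nu_{s,\lambda}\,<\,\infty\, .
$$
\end{proposition}

\begin{proof}
Take a nonzero $s_0$ with $I_\lambda(s_0)<\infty$, and a point $x\in M(s_0)$. We may assume that $r$ is the distance from $x$. Minimize $I_\lambda$ over all holomorphic sections of $K_M^m$ which agree with $s_0$ at $x$. A minimizing sequence is locally bounded by the mean value inequality. So, by Montel's theorem and Fatou's lemma, there is a minimizer $s$. Write
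$$
U\,=\,M(s)\, ,\qquad \nu\,=\,\nu_{s,\lambda}\, ,\qquad \kappa\,=\,\lambda-1\, .
$$

The function $v=\frac{\lambda}{m}\log|s|^2+(1-\lambda)g$ is logarithmic, and $\int_Me^v\omega^n\leq I_\lambda(s)$ because $w\leq 0$. By Lemma \ref{lem log}(1), the function $v+w$ is bounded above. Therefore, $U=M_{v+w}$ admits a complete K\"ahler metric.

Let $\mathcal H\subset L^2(U,\nu)$ be the closed subspace of holomorphic functions, and let $\Pi$ be the orthogonal projection to $\mathcal H$. Note that $1\in\mathcal H$. We will show that
\begin{equation}\label{eq mean}
\int_Uf\,\nu\,=\,f(x)\int_U\nu\ \ \text{ for all }\ f\in\mathcal H\, .
\end{equation}
Take $f\in\mathcal H$ with $f(x)=1$. Since $1<\lambda\leq m$, the section $fs$ is locally square integrable on $M$, and hence it extends holomorphically to $M$. The minimality of $s$ and H\"older's inequality give
$$
\int_U\nu\,\leq\,I_\lambda(fs)\,=\,\int_U|f|^{2\lambda/m}\,\nu\,\leq\,\Big(\int_U|f|^2\,\nu\Big)^{\lambda/m}\Big(\int_U\nu\Big)^{1-\lambda/m}\, .
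$$
So $\Vert 1\Vert\leq\Vert f\Vert$. It follows that $1$ is orthogonal to all elements of $\mathcal H$ vanishing at $x$. This proves \eqref{eq mean}.

For $R>0$, define
$$
\chi\,=\,\frac{\sqrt{\kappa}}{2}\,\min\{\max\{r-1,\,0\},\,R\}\ \ \text{ and }\ \ b\,=\,e^\chi\, .
$$
The functions $b$ and $b^{-1}$ are bounded, and $|\db\chi|\leq\sqrt\kappa/2$ almost everywhere. Regard functions on $U$ as $(n,0)$-forms with values in $K_U^{-1}$. By \eqref{eq curvature}, the metric $\nu$ on $K_U^{-1}$ has curvature $\kappa\omega$. For $f\in\mathcal H$ we have $\db(b^{\pm1}f)=\pm b^{\pm1}f\,\db\chi$, and the solution of this $\db$-equation of least norm is $b^{\pm1}f-\Pi(b^{\pm1}f)$. Hence Theorem \ref{thm L2}(1) gives
\begin{equation}\label{eq angle}
\Vert b^{\pm1}f-\Pi(b^{\pm1}f)\Vert\,\leq\,\frac12\,\Vert b^{\pm1}f\Vert\ \ \text{ for all }\ f\in\mathcal H\, .
\end{equation}

The operator $f\longmapsto\Pi(b^{-1}f)$ on $\mathcal H$ is bounded and self-adjoint, and it is bounded below by $\inf b^{-1}>0$. So it is invertible. Consequently, there is an $f\in\mathcal H$ with
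$$
\Pi(b^{-1}f)\,=\,\Pi(b)\,=:\,y\, .
$$
Applying \eqref{eq angle} to $b\cdot 1$ and to $b^{-1}f$, we get $\Vert y\Vert^2\geq\frac34\Vert b\Vert^2$ and $\Vert y\Vert^2\geq\frac34\Vert b^{-1}f\Vert^2$. In particular, $y$ and $f$ are nonzero. We have
$$
\int_Uf\,\nu\,=\,\langle b^{-1}f,\,b\rangle\,=\,\Vert y\Vert^2+\langle b^{-1}f-y,\,b-y\rangle\, ,
$$
and therefore
\begin{equation}\label{eq lower}
\Big|\int_Uf\,\nu\Big|\,\geq\,\Big(\frac34-\frac14\Big)\Vert b\Vert\,\Vert b^{-1}f\Vert\, .
\end{equation}
On the other hand, $b=1$ on a fixed neighborhood of $x$. So the mean value inequality gives $|f(x)|\leq C\Vert b^{-1}f\Vert$, with $C$ independent of $R$. Combining this with \eqref{eq mean} and \eqref{eq lower}, we conclude that $\Vert b\Vert$ is bounded independently of $R$. The proposition follows by letting $R\to\infty$.
\end{proof}

\begin{theorem}\label{thm volume}
There is a nonzero $s\in H^0(M,K_M^m)$ and a number $\lambda_0\in(0,1)$ such that $I_\lambda(s)<\infty$ for all $\lambda\in[\lambda_0,1]$. In particular,
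$$
\int_M|s|^{2/m}\,\omega^n\,<\,\infty\, .
$$
\end{theorem}

\begin{proof}
Let $h$ be as in Lemma \ref{lem leaf}(4). Fix $0<\delta<\min\{1,\,h^{-2}\}$, and put
$$
c\,=\,\frac{h}{h+\sqrt\delta}\,<\,1\, .
$$
Let $\lambda\in[1+\delta,m]$ be admissible, and let $s$ be given by Proposition \ref{prop decay}. Write $|s|^{2/m}\omega^n=\rho\,\mu$, so that $\nu_{s,\lambda}=\rho^\lambda\mu$. For $0<\tau<\lambda$, H\"older's inequality gives
$$
I_\tau(s)\,\leq\,\Big(\int_Me^{r\sqrt\delta}\,\rho^\lambda\mu\Big)^{\tau/\lambda}
\Big(\int_M\exp\Big(-\frac{\tau\sqrt\delta}{\lambda-\tau}\,r\Big)\mu\Big)^{1-\tau/\lambda}\, .
$$
The first factor is finite by the choice of $s$. The second factor is finite if $\tau\sqrt\delta\geq h(\lambda-\tau)$, which means that $\tau\geq c\lambda$. Thus
\begin{equation}\label{eq step}
I_\tau(s)\,<\,\infty\ \ \text{ for all }\ \tau\in[c\lambda,\,\lambda]\, .
\end{equation}

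By Lemma \ref{lem start}, the number $m$ is admissible. Using \eqref{eq step} finitely many times, we see that $1+\delta$ is admissible. Now use \eqref{eq step} once more, with $\lambda=1+\delta$. Since $h\delta<\sqrt\delta$, we have $\lambda_0:=c(1+\delta)<1$. This completes the proof.
\end{proof}

\section{One-forms along a foliation}

\subsection{The Koszul complex}

For a holomorphic line bundle $E$ on $X$, let $\mathcal A^{p,q}(E)$ denote the space of smooth sections over $X$ of
$$
{\bigwedge}^pF^*\otimes{\bigwedge}^q\overline{F}^*\otimes E\, .
$$
The Dolbeault operators of the leaves give maps $\db:\mathcal A^{p,q}(E)\longrightarrow\mathcal A^{p,q+1}(E)$ with $\db\circ\db=0$. The constant function $1$ defines a nowhere vanishing $\db$-closed element
$$
\mathbf 1\,\in\,\mathcal A^{n,0}(K_F^{-1})\, .
$$
Let $Q$ be a holomorphic line bundle on $X$, and put $E_j=K_F^{-1}\otimes Q^{-j-1}$.

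\begin{lemma}\label{lem Koszul}
Assume that $\alpha\in H^0(X,F^*\otimes Q)$ has no zero. Then there are elements $\xi_j\in\mathcal A^{n-1-j,\,j}(E_j)$, $0\leq j\leq n-1$, such that
\begin{equation}\label{eq chain}
\alpha\wedge\xi_0\,=\,\mathbf 1\ \ \text{ and }\ \ \db\xi_{j-1}\,=\,\alpha\wedge\xi_j\ \ \text{ for }\ 1\leq j\leq n\, ,
\end{equation}
where $\xi_n=0$.
\end{lemma}

\begin{proof}
Take a smooth section $V$ of $F\otimes Q^{-1}$ with $\alpha(V)=1$, and let $\iota_V$ be the contraction with $V$. If $\alpha\wedge\beta=0$, then $\beta=\alpha\wedge\iota_V\beta$. Define
$$
\xi_0\,=\,\iota_V\mathbf 1\ \ \text{ and }\ \ \xi_j\,=\,\iota_V\db\xi_{j-1}\, .
$$
Then $\alpha\wedge\xi_0=\mathbf 1$. If $\alpha\wedge\xi_{j-1}$ is $\db$-closed, then $\alpha\wedge\db\xi_{j-1}=0$. Hence $\alpha\wedge\xi_j=\db\xi_{j-1}$, which is again $\db$-closed. So \eqref{eq chain} follows by induction. Finally, $\xi_n=0$ because $\db\xi_{n-1}$ is of type $(0,n)$.
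\end{proof}

\subsection{Existence of zeros}

\begin{theorem}\label{thm main}
Let $F$ be a regular foliation on a connected complex projective manifold $X$, and assume that $F$ is weakly of general type. Let $Q$ be a nef line bundle on $X$. Then every holomorphic section of $F^*\otimes Q$ vanishes at some point of $X$.
\end{theorem}

\begin{proof}
Assume that $\alpha\in H^0(X,F^*\otimes Q)$ has no zero, and let $\xi_j$ be as in Lemma \ref{lem Koszul}. Take $M$ as in Section \ref{sect leaf}, and take $s$ and $\lambda_0$ as in Theorem \ref{thm volume}. Write
$$
U\,=\,M(s)\, ,\qquad \nu\,=\,\nu_{s,\lambda_0}\,=\,e^u\omega^n\, ,\qquad \kappa\,=\,1-\lambda_0\,>\,0\, .
$$
The function $u=\frac{\lambda_0}{m}\log|s|^2+\kappa(w+g)$ is logarithmic, and $M_u=U$. By Lemma \ref{lem log}(1), it is bounded above, and
\begin{equation}\label{eq finite}
\int_U(1+|\partial u|^2)\,\nu\,<\,\infty\, .
\end{equation}
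Multiplying $s$ by a constant, we may assume that $u\leq -1$. Fix $\epsilon$ as in Lemma \ref{lem log}(2), and set
$$
\nu'\,=\,(-u)^{-\kappa\epsilon}\,\nu\,\leq\,\nu\, .
$$
From \eqref{eq curvature} it follows that
$$
\eta\,:=\,\Theta(\nu')\,=\,\kappa\,\omega_\epsilon\, .
$$
This is a complete K\"ahler form on $U$, and $\eta\geq\kappa\omega/2$.

Since $Q$ is nef, it has a smooth Hermitian metric over $X$ whose curvature $\Theta_Q$ satisfies
$$
-\frac{\kappa}{4n}\,\omega\,\leq\,\Theta_Q\,\leq\,C\omega\, .
$$
The pullback of $E_j$ to $U$ is $K_U^{-1}\otimes Q^{-j-1}$. Equip it with the metric given by $\nu'$ and the metric on $Q$. Its curvature is $-\eta_j$, where
$$
\eta_j\,=\,\eta+(j+1)\Theta_Q\, .
$$
For $0\leq j\leq n-1$ we have $\eta/2\leq\eta_j\leq C\eta$. Hence each $\eta_j$ is a complete K\"ahler form, and it defines the same spaces of $L^2$ forms as $\eta$. Therefore, Theorem \ref{thm L2}(2) applies to the $E_j$-valued forms on $U$ of total degree $n-1$ which are $L^2$ for $\eta$. Note also that $\alpha$ is bounded for $\eta$, because $X$ is compact and $\eta\geq\kappa\omega/2$. So the exterior product with $\alpha$ takes $L^2$ forms to $L^2$ forms.

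We will now show that the pullback of $\xi_j$ to $U$ is $L^2$. Using the isomorphism
$$
{\bigwedge}^{n-1-j}T^*U\otimes K_U^{-1}\,=\,{\bigwedge}^{j+1}TU\, ,
$$
regard $\xi_j$ as a $(0,j)$-form with values in $\bigwedge^{j+1}TU\otimes Q^{-j-1}$. Let $|\xi_j|_\eta$ and $|\xi_j|_\omega$ be the norms of this tensor defined by $\eta$ and $\omega$ respectively, together with the metric on $Q$. The square of the $L^2$ norm in question is a constant multiple of
$$
\int_U|\xi_j|_\eta^2\,\nu'\, .
$$
The function $|\xi_j|_\omega$ is bounded, because $\xi_j$ is smooth on $X$. Since $\eta\geq\kappa\omega/2$, passing from $\omega$ to $\eta$ increases the norm of a $(0,j)$-form by at most a constant factor. By \eqref{eq compare}, we also have $\eta\leq C(\omega+i\partial u\wedge\db u)$. The eigenvalues of $\omega+i\partial u\wedge\db u$ with respect to $\omega$ are $1,\ldots,1$ and $1+|\partial u|^2$. So passing from $\omega$ to $\eta$ increases the squared norm of an element of $\bigwedge^{j+1}TU$ by a factor of at most $C(1+|\partial u|^2)$. Consequently,
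$$
|\xi_j|_\eta^2\,\leq\,C(1+|\partial u|^2)\, ,
$$
and $\xi_j$ is $L^2$ by \eqref{eq finite}.

Set $y_n=0$. By descending induction we construct $E_j$-valued $L^2$ forms $y_j$ on $U$ of type $(n-1-j,\,j-1)$, for $j=n-1,\ldots,1$, such that the $L^2$ forms
$$
\beta_j\,:=\,\xi_j+\alpha\wedge y_{j+1}\, ,\qquad 0\leq j\leq n-1\, ,
$$
are $\db$-closed. The form $\beta_{n-1}=\xi_{n-1}$ is $\db$-closed by \eqref{eq chain}. Assume that $\beta_j$ is $\db$-closed for some $j\geq 1$. By Theorem \ref{thm L2}(2), there is an $L^2$ form $y_j$ with $\db y_j=\beta_j$. Using \eqref{eq chain},
$$
\db\beta_{j-1}\,=\,\alpha\wedge\xi_j-\alpha\wedge\beta_j\,=\,-\alpha\wedge\alpha\wedge y_{j+1}\,=\,0\, .
$$
This completes the induction.

Now $\beta_0$ is a $\db$-closed $L^2$ form of type $(n-1,0)$, so $\beta_0=0$ by Theorem \ref{thm L2}(2). But then
$$
\mathbf 1\,=\,\alpha\wedge\xi_0\,=\,\alpha\wedge\beta_0\,=\,0
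$$
on $U$, which is a contradiction. Therefore, $\alpha$ has a zero.
\end{proof}

In view of \eqref{eq adjunction}, we have the following:

\begin{corollary}\label{cor main}
Let $F$ be a regular foliation on a connected complex projective manifold $X$. If $F$ or $X$ is of general type, then every holomorphic one-form along $F$ has a zero. In particular, every holomorphic one-form on $X$ annihilates the subspace $F_x\subset T_xX$ for some $x\in X$.
\end{corollary}

For $F=TX$, this is the theorem of Popa and Schnell on manifolds of general type.

If the positivity of $K_F$ is given by a smooth metric, then it is needed only in the direction of the leaves, and $X$ need not be projective.

\begin{proposition}\label{prop positive}
Let $F$ be a regular holomorphic foliation on a compact complex manifold $X$. Assume that $K_F$ has a smooth Hermitian metric whose curvature is positive on every leaf. Then every holomorphic one-form along $F$ has a zero.
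\end{proposition}

\begin{proof}
Let $\omega$ be the restriction of the curvature to the leaves. The dual metric on $K_F^{-1}$ is a volume form $\mu$ along the leaves, and $\Theta(\mu)=\omega$. Let $M$ be the universal cover of any leaf. Put $Z=\emptyset$, $w=0$ and $g=\log(\mu/\omega^n)$. Since $g$ is a smooth function on the compact manifold $X$, all four statements of Lemma \ref{lem leaf} hold. Lemma \ref{lem log} and Section \ref{sect volume} use only these statements. So the proof of Theorem \ref{thm main} applies, with $Q$ the trivial line bundle equipped with the constant metric.
\end{proof}

\subsection{Transverse symmetries}

An \textit{infinitesimal transverse symmetry} of $F$ is a holomorphic section of $N_F$ whose local lifts $\widetilde v$ to $TX$ satisfy the condition $[\widetilde v,F]\subset F$. Equivalently, it is a section of $N_F$ which is flat for the Bott connection. It need not lift to a vector field on $X$.

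\begin{corollary}\label{cor symmetry}
Let $F$ be a regular foliation on a connected complex projective manifold $X$. If $F$ or $X$ is of general type, then every infinitesimal transverse symmetry of $F$ has a zero.
\end{corollary}

\begin{proof}
Let $v$ be an infinitesimal transverse symmetry without zeros, and let $G\subset TX$ be the inverse image of the line subbundle of $N_F$ generated by $v$. Then $G$ is a regular foliation, and $G/F$ is a trivial line bundle. Hence $K_G\cong K_F$, so $G$ or $X$ is of general type. The quotient map $G\longrightarrow G/F\cong\mathcal O_X$ is a one-form along $G$ without zeros. This contradicts Corollary \ref{cor main}.
\end{proof}

\begin{remark}
Let $F$ be the relative tangent bundle of a smooth morphism from $X$ to an elliptic curve. A nonzero vector field on the curve is a transverse symmetry without zeros, so Corollary \ref{cor symmetry} says that the relative canonical bundle is not big. This special case is known, and it underlies the isotriviality theorems over elliptic curves in \cite{Mi}, \cite{Kov} and \cite{VZ}. Corollary \ref{cor symmetry} extends it to foliations which are not fibrations.
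\end{remark}

\end{document}
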